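\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Leb}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PH}{\mathcal{PH}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\vep}{\varepsilon}

\title[Physical measures and vanishing exponents]
{Physical measures and vanishing exponents\\ for one-dimensional center direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

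\begin{document}

\begin{abstract}
We prove that every partially hyperbolic $C^k$, $k>1$ diffeomorphism with one-dimensional
center has finitely many ergodic SRB measures, hyperbolic or not, unless some strong unstable
disk is neutral: at almost every point of that disk the center derivative stays bounded and yet
does not decay faster than polynomially. If there is no such disk and the strong unstable
foliation is minimal, there is a unique physical measure and its basin has full volume.

No center foliation, accessibility, bunching, or transversality is needed. Measures with zero
center exponent are handled through the fluctuations of the center derivative, which produce a
substitute for hyperbolic times. We also exhibit an open set of diffeomorphisms whose unique
physical measure varies continuously while its center exponent changes sign.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
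\tableofcontents

\section{Introduction}

Consider a diffeomorphism $f$ of a closed Riemannian manifold $N$. The \emph{limit measures} of a
point $z\in N$ are the weak$^*$ accumulation points of the sequence
\begin{equation}\label{eq.empirical}
\frac1n\sum_{j=0}^{n-1}\delta_{f^j(z)}.
\end{equation}
The \emph{basin} $B(\mu)$ of an invariant probability $\mu$ consists of the points for which
\eqref{eq.empirical} converges to $\mu$, and $\mu$ is \emph{physical} if its basin has positive
volume. Palis~\cite{Pa00} conjectured that typical systems have finitely many physical measures,
whose basins contain almost every point.

For partially hyperbolic diffeomorphisms with one-dimensional center, the obstacle is the
presence of Gibbs $u$-states with zero center Lyapunov exponent (see \cite{CYZ,HYY}). Viana,
Yang~\cite{VY} overcame it for accessible maps with circle center leaves and absolutely
continuous center stable foliation, by showing that a zero exponent forces the center to be
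isometric. Without those assumptions there is no such rigidity, and the logarithm of the center
derivative may wander like a centered random walk. We show that this wandering is itself enough
to control the measures.

Let $\PH^k_1(N)$ be the space of partially hyperbolic $C^k$ diffeomorphisms with one-dimensional
center bundle $E^c$. Throughout, $k>1$ is a real number. Let $\beta>0$ be a H\"older exponent for
$Df$ and for the invariant bundles. We call a disk $D$ inside a strong unstable leaf
\emph{bounded} if
\begin{equation}\label{eq.bounded}
\sup_{n\ge0}\|Df^n\mid E^c_x\|<\infty\ \text{ for almost every }x\in D,
\qquad \sup_{n\ge0}\int_D\|Df^n\mid E^c\|^\beta<\infty,
\end{equation}
relative to the volume on the leaf. We call it \emph{neutral} if it is bounded and
\begin{equation}\label{eq.neutral}
\sum_{n\ge0}\|Df^n\mid E^c_x\|^\beta=\infty\ \text{ for almost every }x\in D.
\end{equation}
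Thus a disk fails to be neutral as soon as, on a subset of positive measure, the center
derivative is unbounded, however slowly it grows, or decays like $n^{-q}$ with $q>1/\beta$.

\begin{main}\label{t.minimal}
Suppose $f\in\PH^k_1(N)$ has no neutral disk, and the orbit of every strong unstable leaf is
dense. Then $f$ has a unique physical measure. It is an ergodic SRB measure and its basin has
full volume in $N$. If its center exponent is negative or zero, it is the only Gibbs $u$-state.
\end{main}

By Crovisier, Potrie~\cite{CPot}, the strong unstable foliation is minimal for a $C^1$ open and
dense subset of the robustly transitive non-Anosov maps in this class. Finiteness does not
require any topological assumption:

\begin{main}\label{t.dichotomy}
For every $f\in\PH^k_1(N)$, either there is a neutral disk, or $f$ has only finitely many ergodic
SRB measures and the limit measures of almost every point are convex combinations of them.
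\end{main}

The first alternative is needed, as one sees from the product of an Anosov map with the identity
of the circle. The next result shows that physical measures with zero exponent do occur in the
second alternative, and that they cannot be avoided in one-parameter families.

\begin{main}\label{t.example}
There is a non-empty connected open set $\cU\subset\PH^k_1(\TT^3)$ of maps without bounded disks
such that every $f\in\cU$ has a unique physical measure $\mu_f$, whose basin has full volume.
The measure $\mu_f$ and its center exponent depend continuously on $f$, and the exponent takes
negative, zero, and positive values on $\cU$.
\end{main}

We do not treat systems with neutral disks, such as the rotation extensions in \cite{VY}, nor do
we prove that the absence of neutral disks is a dense property. So the conjecture of Palis for
this class is not settled here.

\section{Statement of results}

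\subsection{Basic concepts}

Partial hyperbolicity means that there is a dominated $Df$-invariant splitting
$TN=E^u\oplus E^c\oplus E^s$ with $E^u$ uniformly expanded and $E^s$ uniformly contracted. The
strong foliations $\cW^u$ and $\cW^s$, tangent to $E^u$ and $E^s$, are absolutely continuous. We
fix any $\beta\in(0,1]$ such that $Df$, $E^u$, and $E^c$ are $\beta$-H\"older, with uniform
constants on a $C^k$ neighborhood of $f$ (see \cite{HPS,BDV}).

We write $d^u$ and $\Leb^u$ for distance and volume along strong unstable leaves. A
\emph{$\cW^u$-disk} is an open ball $\cW^u_s(x)$ for $d^u$, and a \emph{$cu$-disk} is a $C^1$ disk
whose tangent space is $E^u\oplus E^c$ at every point. A \emph{$u$-lamination} is a non-empty
compact invariant union of strong unstable leaves. The topological hypothesis of
Theorem~\ref{t.minimal} says that $N$ is the only $u$-lamination.

An invariant probability is a \emph{Gibbs $u$-state} if its conditional measures along $\cW^u$
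are absolutely continuous, and an \emph{SRB measure} if this holds along its Pesin unstable
manifolds. Its center exponent is $\lambda^c(\mu)=\int\log\|Df\mid E^c\|\,d\mu$. Ergodic SRB
measures are Gibbs $u$-states, and for ergodic measures with $\lambda^c\le0$ the two notions
coincide.

\subsection{Isolated states}

An ergodic Gibbs $u$-state $\mu$ is \emph{neutral} if $\lambda^c(\mu)=0$ and its support contains
a neutral disk. It is \emph{isolated} if there is an open set $U$ such that $\mu(U)>0$ and
$\nu(U)=0$ for every other ergodic Gibbs $u$-state $\nu$. We then say that $U$ isolates $\mu$.
Our central result is the following.

\begin{main}\label{t.isolated}
Let $f\in\PH^k_1(N)$. Every ergodic Gibbs $u$-state with $\lambda^c\le0$ is isolated or neutral.
\end{main}

For negative exponent this is known, and follows from the absolute continuity of Pesin stable
manifolds \cite{BV}. For zero exponent these manifolds do not contain the center direction, and
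nearby unstable disks need not contain any sets of positive measure that are asymptotic to each
other.

\subsection{Physical measures}

Call an ergodic SRB measure \emph{thin} if its center exponent vanishes and its support contains
no $cu$-disk. Theorem~\ref{t.dichotomy} is contained in the next statement.

\begin{main}\label{t.finite}
Suppose $f\in\PH^k_1(N)$ has no neutral Gibbs $u$-state. Then
\begin{enumerate}
\item $f$ has finitely many ergodic SRB measures, and those which are not thin are physical;
\item almost every point either lies in the basin of one of these measures, or has only convex
combinations of the thin ones as limit measures;
\item if at most one of them is thin, or if every minimal $u$-lamination is $s$-transverse, then
$f$ has finitely many physical measures and their basins cover almost all of $N$.
\end{enumerate}
\end{main}

Here $s$-transversality is the topological condition of Avila, Crovisier,
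Wilkinson~\cite[Section~1.3]{ACW}: each leaf contains arbitrarily close pairs of paths that cross
each other when viewed along $\cW^s$. It is used only in part (3), through a theorem of theirs.
The second possibility in part (2) allows for divergent time averages, a phenomenon found in
$\PH^\infty_1(\TT^3)$ by Crovisier, Yang, Zhang~\cite{CYZ}.

Finiteness was first obtained for mostly contracting and for mostly expanding center, by Bonatti,
Viana~\cite{BV} and Alves, Bonatti, Viana~\cite{ABV}; see also Alves, Dias, Luzzatto,
Pinheiro~\cite{ADLP} and Andersson, V\'asquez~\cite{AV}. For one-dimensional center, \cite{CYZ}
and Hua, Yang, Yang~\cite{HYY} showed that the remaining difficulty lies in the zero exponents.
Cao, Mi~\cite{CM,MC} and Burguet~\cite{Bu} proved finiteness, even with several one-dimensional
center bundles, when all the relevant measures are hyperbolic. Zero exponents have been handled
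in two ways. One relies on absolute continuity of the center stable foliation and the invariance
principle (\cite{VY} and Crovisier, Poletti~\cite{CPol}). The other relies on quantitative
transversality. It was developed by Tsujii~\cite{Ts} for generic surface endomorphisms, by
Bortolotti~\cite{Bor} for some three-dimensional attractors with Lipschitz stable foliation, and
recently by Tsujii, Zhang~\cite{TZ} for very smooth perturbations of time-one maps of generic
conservative Anosov flows in dimension three. The proof of Theorem~\ref{t.isolated} uses neither
mechanism, and works in every dimension and for every $k>1$.

\subsection{Stability}

When there are no bounded disks, our estimates do not deteriorate as the center exponent
approaches zero from either side.

\begin{main}\label{t.stable}
Suppose $f\in\PH^k_1(N)$ has no bounded disk. Then the same holds on a $C^k$ neighborhood $\cU$
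of $f$, and the number of ergodic SRB measures is bounded on $\cU$. If, in addition, $N$ is the
only $u$-lamination of $f$, then $\cU$ can be chosen so that every $g\in\cU$ satisfies the
conclusions of Theorem~\ref{t.minimal} and its physical measure depends continuously on $g$.
\end{main}

The main tool is a weakening of the hyperbolic times of \cite{ABV}: we consider orbit segments
along which the $\beta$-th powers of the center derivative have bounded sum. In
Section~\ref{s.gibbs} we show that a state is isolated if its typical points are the endpoints of
arbitrarily long such segments. This combines the Denjoy--Schwartz distortion argument with a
comparison of dynamical balls in the spirit of Bowen~\cite{Bow}; a related Gibbs property at
hyperbolic times appears in \cite{Bu}. In Section~\ref{s.fluct} we prove that such segments exist
even when the exponent is zero. The idea of looking at the records of the derivative comes from
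the use of ladder times for critical random affine recursions (Babillot, Bougerol,
Elie~\cite{BBE}, Peign\'e, Woess~\cite{PW}), although no independence or mixing is available
here. The theorems are deduced in Sections~\ref{s.finite} and~\ref{s.example}.

\section{Gibbs $u$-states}\label{s.gibbs}

The statements do not depend on the Riemannian metric, so we use an adapted one \cite{Go}. In
particular $\|Df^{-1}\mid E^u\|\le\lambda<1$. For $n\in\mathbb Z$ consider the multiplicative
cocycles
$$
w_n(x)=\|Df^n\mid E^c_x\|^\beta \quad\text{and}\quad J_n(x)=|\det Df^n\mid E^u_x|.
$$
Fix a small $r>0$ such that $d^u\le 2d$ on pairs of points with $d^u\le 2r\sup\|Df\|$. The
\emph{plaque} of $y$ is $P(y)=\cW^u_r(y)$. Induction on $j$, followed by backward contraction,
gives
\begin{equation}\label{eq.expansive}
\left.\begin{array}{l} d^u(y,y')\le 2r\\ d(f^jy,f^jy')\le r\ \text{ for }0\le j\le n\end{array}\right\}
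\ \Longrightarrow\ d^u(f^jy,f^jy')\le 2r\lambda^{n-j}\ \text{ for }0\le j\le n.
\end{equation}
We use two kinds of dynamical balls:
$$
B_n(z,s)=\{y: d(f^jy,f^jz)<s\text{ for }0\le j\le n\},\qquad B^u_n(x,s)=f^{-n}\big(\cW^u_s(f^nx)\big).
$$
By bounded distortion, there is $C_0>1$ such that $w_n$ and $J_n$ vary by a factor of at most
$C_0$ on every $B^u_n(x,10r)$. Hence, for $s\le10r$, the volume of $B^u_n(x,s)$ is comparable to
$s^{\dim E^u}/J_n(x)$. Let $V$ be an upper bound for the volume of the disks $\cW^u_{10r}(y)$.
The letters $c$, $C$ stand for positive constants that may change from line to line.

The following facts are in \cite[Section~11.2]{BDV}; see also \cite{CYZ,HYY}.

\begin{proposition}\label{p.gibbs}
\begin{enumerate}
\item Gibbs $u$-states exist, their supports are $u$-laminations, and almost all their ergodic
components are Gibbs $u$-states. If $f_n\to f$ in the $C^k$ topology, every limit of Gibbs
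$u$-states of $f_n$ is a Gibbs $u$-state of $f$.
\item The limit measures of almost every point of $N$ are Gibbs $u$-states.
\item For every Gibbs $u$-state $\nu$ and every Borel set $A$,
\begin{equation}\label{eq.fubini}
C^{-1}\nu(A)\le\int\Leb^u(A\cap P(y))\,d\nu(y)\le C\nu(A).
\end{equation}
\end{enumerate}
\end{proposition}

To get \eqref{eq.fubini}, apply Fubini's theorem on each plaque of a foliated box, where the
conditional densities of $\nu$ are bounded away from zero and infinity. Note that if $\nu$ is
ergodic then, for $\nu$-almost every $y$, almost all of $P(y)$ lies in $B(\nu)$.

For positive exponents we rely on the next proposition. Part (1) is the main theorem of
\cite{ADLP}, applied to $E^u\oplus E^c$ in an adapted metric for which the two factors are almost
orthogonal; see also \cite[Theorem~A]{CYZ}. Part (2) is standard Pesin theory \cite{LY,ABV}.

\begin{proposition}\label{p.positive}
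\begin{enumerate}
\item Given $a>0$, there are finitely many ergodic SRB measures with positive center exponent
whose basins contain almost every $z$ such that $\limsup\frac1n\log\|Df^n\mid E^c_z\|>a$.
\item If $\mu$ is an ergodic SRB measure with $\lambda^c(\mu)>0$, the local unstable manifold of
$\mu$-almost every point is a $cu$-disk contained in $\supp\mu$, almost all of which lies in
$B(\mu)$.
\end{enumerate}
\end{proposition}

Saturating by $\cW^s$, we see in (2) that $\mu$-almost every point has a neighborhood contained
in $B(\mu)$ up to zero volume. So $\mu$ is physical, and:

\begin{corollary}\label{c.positive}
Let $\mu$ and $\nu$ be ergodic SRB measures with positive center exponent. If $\supp\nu$ meets an
open set contained in $B(\mu)$ up to zero volume, then $\nu=\mu$.
\end{corollary}

We also need a covering lemma of Vitali type.

\begin{lemma}\label{l.vitali}
Let $d_0\le d_1\le\cdots$ be distances defining the topology of a separable space. Let $s>0$ and
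let an integer $n(x)\ge0$ be given for each $x$ in a subset $X$. Then there are countably many
$x_i\in X$ such that the $d_{n(x_i)}$-balls of radius $s$ around the $x_i$ are disjoint, and those
of radius $2s$ cover $X$.
\end{lemma}

\begin{proof}
For $n=0,1,\dots$ in turn, select a maximal family of points with $n(x)=n$ whose balls are disjoint
from each other and from the balls already selected. The ball of any $x\in X$ meets the ball of
some $x_i$ with $n(x_i)\le n(x)$, and then $d_{n(x_i)}(x,x_i)<2s$.
\end{proof}

It will be applied to $d^u(f^nx,f^ny)$ on a leaf and to $\max_{0\le j\le n}d(f^{-j}x,f^{-j}y)$ on $N$.

\subsection{Summable orbit segments}

We say that the pair $(z,n)$ is \emph{$K$-summable} if $\sum_{j=0}^n w_j(z)\le K$.

\begin{lemma}\label{l.bowen}
Given $K\ge1$ there are $\rho\in(0,r/4)$, $\delta>0$, and $C>0$ such that, for every $K$-summable
pair $(z,n)$,
\begin{enumerate}
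\item $\sum_{j=0}^n d(f^jy,f^jz)^\beta\le C$ for every $y\in B_n(z,2\rho)$;
\item $\Leb^u(P\cap B_n(z,2\rho))\le C/J_n(z)$ for every plaque $P$;
\item $\Leb^u(\cW^u_\rho(y)\cap B_n(z,\rho))\ge C^{-1}/J_n(z)$ for every $y$ with $d(y,z)<2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a narrow cone field around $E^c\oplus E^s$, invariant under $Df^{-1}$. There is $r_0>0$ such
that every point is the center of a disk of radius $r_0$ and dimension $\dim E^s+1$ tangent to the
cone field. Let $\Delta$ be the preimage under $f^n$ of such a disk centered at $f^nz$. If $v$ is
tangent to $\Delta$ at $y$, then $Df^jv$ is in the cone for $0\le j\le n$, so its norm is comparable
to that of its component in $E^c\oplus E^s$. By domination,
$$
\|Df^jv\|\le C_1\,w_j(y)^{1/\beta}\,\|v\|\quad\text{for }0\le j\le n,
$$
where $C_1$ depends only on $f$. Let $H$ be a $\beta$-H\"older constant for $\log\|Df\mid E^c\|$, and
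choose $\rho_1>0$ with $H(2C_1\rho_1)^\beta K\le\log2$ and $2C_1\rho_1K^{1/\beta}<r_0$. Every curve
$\gamma\subset\Delta$ that starts at $z$ and has length $\ell\le\rho_1$ satisfies
$$
\operatorname{length}(f^j\gamma)\le 2C_1\ell\,w_j(z)^{1/\beta}\quad\text{for }0\le j\le n.
$$
Indeed, if this holds for all indices less than $j$, summability gives
$w_j(y)^{1/\beta}\le2w_j(z)^{1/\beta}$ for $y\in\gamma$, and so it holds for $j$. The case $j=n$ shows
that $\gamma$ does not reach the boundary of $\Delta$. Thus $\Delta$ has inner radius at least $\rho_1$
around $z$.

The cone field is uniformly transverse to $\cW^u$. So, if $d(y,z)$ is small in terms of $\rho_1$, there
is $y^*\in\Delta\cap\cW^u(y)$ whose distances to $y$ in the leaf and to $z$ in $\Delta$ are
$O(d(y,z))$. Hence, for some uniform $C_2$,
\begin{equation}\label{eq.star}
d^u(y,y^*)\le C_2\,d(y,z),\qquad d(f^jy^*,f^jz)\le C_2\,d(y,z)\,w_j(z)^{1/\beta}\quad(0\le j\le n).
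\end{equation}
Recall that $w_j(z)\le K$. If $\rho$ is small and $y\in B_n(z,2\rho)$, we may therefore apply
\eqref{eq.expansive} to $y$ and $y^*$. Together with \eqref{eq.star}, this gives (1). It follows
that $J_n$ is comparable to $J_n(z)$ on $B_n(z,2\rho)$.

If $y\in P\cap B_n(z,2\rho)$, then \eqref{eq.expansive} shows that this intersection is contained
in $B^u_n(y,3r)$. That gives (2). Finally, if $\delta$ is small and $d(y,z)<2\delta$, then
\eqref{eq.star} yields $d^u(y,y^*)<\rho/2$ and $y^*\in B_n(z,\rho/2)$. So the set in (3) contains
$B^u_n(y^*,\rho/2)$.
\end{proof}

\subsection{Summable future}

We say that an ergodic Gibbs $u$-state is \emph{contracting} if its support contains a
$\cW^u$-disk in which $\sum_{n\ge0}w_n<\infty$ on a subset of positive measure. By
\eqref{eq.fubini}, this is the case when $\lambda^c<0$. Such states behave as in \cite{BV}.

\begin{proposition}\label{p.future}
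A contracting state $\mu$ is physical. It is isolated by an open set $U$ such that almost every
point whose forward orbit visits $U$ infinitely often lies in $B(\mu)$.
\end{proposition}

\begin{proof}
There are $K$, a point $p\in\supp\mu$, and a compact set $E\subset P(p)\cap B(p,\delta)$ of
positive $\Leb^u$-measure on which $\sum_{n\ge0}w_n\le K$. Here $\delta$ is given by
Lemma~\ref{l.bowen}. Let $U=B(p,\delta)$.

Take $y\in U$ and a compact set $E'\subset E$. Let $F_n$ be the set of points $y'$ in the closure
of $\cW^u_\rho(y)$ for which there is $z\in E'$ with $d(f^jy',f^jz)\le\rho$ for $0\le j\le n$.
Choose a maximal family of $z_i\in E'$ with disjoint balls $B_n(z_i,\rho)$. The balls
$B_n(z_i,2\rho)$ cover $E'$, so Lemma~\ref{l.bowen} gives
$$
\Leb^u(F_n)\ge C^{-1}\sum_i J_n(z_i)^{-1}\ge C^{-2}\Leb^u(E').
$$
The $F_n$ are compact and decreasing. By compactness of $E'$ and Lemma~\ref{l.bowen}(1), each point
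of their intersection is forward asymptotic to a point of $E'$. Thus the points of $P(y)$ that are
asymptotic to points of $E'$ have measure at least $C^{-2}\Leb^u(E')$.

Since $\mu(U)>0$, we may first choose $y$ so that almost all of $P(y)$ is in $B(\mu)$. This shows
that $E\setminus B(\mu)$ has measure zero. Then, taking $E'\subset E\cap B(\mu)$ of positive
measure, we find $c>0$ such that
\begin{equation}\label{eq.capture}
\Leb^u(P(y)\cap B(\mu))\ge c\quad\text{for every }y\in U.
\end{equation}
So $\mu$ is physical. Also, the basin of any ergodic Gibbs $u$-state that gives positive weight to
$U$ meets $B(\mu)$. Hence $U$ isolates $\mu$.

Suppose the last assertion fails. Then some leaf contains a compact set $X$ of positive measure,
disjoint from $B(\mu)$, whose points visit $U$ infinitely often. Let $O$ be a neighborhood of $X$ in
the leaf. For $x\in X$ choose $n(x)$ with $f^{n(x)}x\in U$ and $B^u_{n(x)}(x,r)\subset O$.
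Lemma~\ref{l.vitali}, bounded distortion, and \eqref{eq.capture} give
$\Leb^u(O\setminus X)\ge\Leb^u(O\cap B(\mu))\ge c'\Leb^u(X)$, with $c'>0$ independent of $O$. This is
false when $O$ is small enough.
\end{proof}

\subsection{Summable past}

We call $n\ge0$ a \emph{$K$-summable time} of $x$ if the pair $(f^{-n}x,n)$ is $K$-summable, that is, if
\begin{equation}\label{eq.time}
\sum_{j=0}^n w_{-j}(x)\le K\,w_{-n}(x).
\end{equation}

\begin{proposition}\label{p.past}
Let $\mu$ be an ergodic Gibbs $u$-state such that $\mu$-almost every point has infinitely many
$K$-summable times. Then $\mu$ is isolated by a ball $B(p,\delta)$ with $p\in\supp\mu$, where
$\delta$ is the constant in Lemma~\ref{l.bowen}.
\end{proposition}

\begin{proof}
Cover $\supp\mu$ by finitely many balls of radius $\delta$ centered in $\supp\mu$. For one of them,
$U$, there is a set $X$ with $\mu(X)>0$ such that every $x\in X$ has infinitely many $K$-summable
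times $n$ with $f^{-n}x\in U$. We may assume that the backward time averages of all $x\in X$
converge to $\mu$.

Let $\nu$ be an ergodic Gibbs $u$-state with $\nu(U)>0$. By Lemma~\ref{l.bowen} and
\eqref{eq.fubini}, there is $c>0$ such that
\begin{equation}\label{eq.compare}
\nu(B_n(z,\rho))\ge c\,\mu(B_n(z,2\rho))\quad\text{for every $K$-summable $(z,n)$ with $z\in U$.}
\end{equation}
Fix a Lipschitz function $\chi$ and $\vep>0$. Given $n_0$, choose for each $x\in X$ a time
$n(x)\ge n_0$ as above such that
\begin{equation}\label{eq.average}
\Big|\frac1n\sum_{j=1}^n\chi(f^{-j}x)-\int\chi\,d\mu\Big|<\vep\quad\text{for }n=n(x).
\end{equation}
Write $T(x,s)=f^{n}(B_{n}(f^{-n}x,s))$ with $n=n(x)$. By Lemma~\ref{l.vitali} there are $x_i\in X$
such that the $T(x_i,\rho)$ are disjoint and the $T(x_i,2\rho)$ cover $X$. Both measures are
invariant, so \eqref{eq.compare} gives
$$
\nu\Big(\bigcup_iT(x_i,\rho)\Big)\ge c\,\mu(X).
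$$
By Lemma~\ref{l.bowen}(1), if $n_0$ is large then every point of this union satisfies
\eqref{eq.average} for some $n\ge n_0$, with $2\vep$ in place of $\vep$. The lower bound does not
depend on $n_0$. So the points that satisfy this for infinitely many $n$ have positive
$\nu$-measure, and the ergodic theorem gives $|\int\chi\,d\nu-\int\chi\,d\mu|\le2\vep$. As $\chi$ and
$\vep$ are arbitrary, $\nu=\mu$.
\end{proof}

\section{Unbounded center derivative}\label{s.fluct}

In this section $\Lambda$ is a $u$-lamination that contains no bounded disk. The goal is to prove:

\begin{proposition}\label{p.times}
There is $K$ such that, for every ergodic Gibbs $u$-state $\mu$ supported in $\Lambda$ with
$\lambda^c(\mu)\le0$, $\mu$-almost every point has infinitely many $K$-summable times.
\end{proposition}

\subsection{Growth of moments}

Define
$$
m_n=\inf_{y\in\Lambda}\int_{P(y)}w_n\,d\Leb^u .
$$

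\begin{lemma}\label{l.growth}
We have $m_n\to\infty$. If $\Lambda=N$, this holds uniformly on a $C^k$ neighborhood of $f$, and no
map in that neighborhood has a bounded disk.
\end{lemma}

\begin{proof}
Fix $y\in\Lambda$ and let $D=\cW^u_{r/2}(y)$. We claim that there are finitely many $x_i\in D$ and
$n_i\ge1$ such that the balls $B^u_{n_i}(x_i,2r)$ are disjoint, are contained in $\cW^u_{3r/4}(y)$, and
\begin{equation}\label{eq.gain}
\sum_i \frac{w_{n_i}(x_i)}{J_{n_i}(x_i)}>2C_0^2 .
\end{equation}
One of the two conditions in \eqref{eq.bounded} fails for $D$. If the first one does, then
$\sup_n w_n=\infty$ on a set $X\subset D$ of positive measure. Given $T$, choose for each $x\in X$ a
large $n(x)$ with $w_{n(x)}(x)\ge T$, and apply Lemma~\ref{l.vitali} with $s=2r$. The sum in
\eqref{eq.gain} over the resulting family is at least $cT\Leb^u(X)$. If the second condition fails,
take $X=D$ and $n(x)$ equal to a large constant $n$. Then the sum is at least $c\int_Dw_n$. In both
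cases it can be made as large as we please, and a finite subfamily proves the claim.

Strong unstable leaves vary continuously with the point and the map. So for every $y'$ near $y$
there are points $x'_i$ near $x_i$ satisfying \eqref{eq.gain}, such that the balls $B^u_{n_i}(x'_i,r)$
are disjoint and contained in $P(y')$. The same holds for nearby maps. By compactness, every plaque
in $\Lambda$ contains such a family with all $n_i$ at most some fixed $l$. For $n\ge l$, a change of
variables gives
$$
\int_{B^u_{n_i}(x'_i,r)}w_n\,d\Leb^u\ge C_0^{-2}\,\frac{w_{n_i}(x'_i)}{J_{n_i}(x'_i)}\,m_{n-n_i}.
$$
Hence $m_n\ge2\min\{m_{n-1},\dots,m_{n-l}\}$, and so $m_n\to\infty$, with the stated uniformity.
For the last assertion, note that every $\cW^u$-disk has an iterate that contains a plaque.
\end{proof}

\begin{corollary}\label{c.SH}
If $\lambda^p\le1/10$, then every disk $\cW^u_{2r}(y)$ with $y\in\Lambda$ contains a point $x$ such that
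$w_p(f^{jp}x)\ge m_p/(C_0V)$ for all $j\ge0$.
\end{corollary}

\begin{proof}
Choose successively $x_0\in P(y)$ and $x_{j+1}\in P(f^px_j)$ with $w_p(x_j)\ge m_p/V$ for all $j$. The
points $f^{-jp}x_j$ converge to some $x\in\cW^u_{2r}(y)$, and $f^{jp}x\in B^u_p(x_j,2r)$ for every $j$.
\end{proof}

Taking $p$ large, we get the \emph{SH property} of Pujals, Sambarino~\cite{PS}: there are $c>0$ and
$\sigma>1$ such that every $\cW^u_{2r}(y)\subset\Lambda$ contains a point $x$ with
$\|Df^n\mid E^c_{f^l x}\|\ge c\,\sigma^n$ for all $n,l\ge0$.

\subsection{A submartingale}

For the rest of this section fix $p$ with $\lambda^p\le1/10$ and $m_p\ge2C_0^2V$, and write
$$
F=f^p,\qquad \omega_j=w_{jp},\qquad M=C_0\max\omega_1 .
$$
In place of a Markov partition we use nested cubes, built as in Christ~\cite{Ch}.

\begin{lemma}\label{l.cubes}
Given a strong unstable leaf and an integer $h\ge1$, there are countable Borel partitions
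$\cQ_0,\dots,\cQ_h$ of the leaf, each refining the previous one, such that every $Q\in\cQ_j$ satisfies
$P(q)\subset F^j(Q)\subset\cW^u_{9r/2}(q)$ for some $q$.
\end{lemma}

\begin{proof}
Let $s=4r$. In the $j$-th iterate of the leaf choose a maximal $s$-separated set $X_j$, and a Borel
map $\pi_j$ sending each point to a nearest point of $X_j$. For $x$ in the leaf, put
$\xi_h(x)=\pi_h(F^hx)$ and $\xi_j(x)=\pi_j(F^{-1}\xi_{j+1}(x))$ for $j<h$. By downward induction,
$d^u(F^jx,\xi_j(x))\le10s/9<9r/2$. If $q\in X_j$ and $F^jx\in P(q)$, then $\xi_j(x)=q$. This is clear
for $j=h$, and for $j<h$ it holds because $d^u(F^{-1}\xi_{j+1}(x),q)<s/9+s/4<s/2$. Let $\cQ_j$ be the
partition into level sets of $\xi_j$.
\end{proof}

Take the leaf inside $\Lambda$. We view each atom of $\cQ_0$ as a probability space, with normalized
volume $\PP$ and with the filtration $(\cF_j)_{j\le h}$ generated by the $\cQ_j$. The atoms that meet
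$P(y)$ lie in $\cW^u_{10r}(y)$. So, by \eqref{eq.fubini}, for every Borel set $A$ and every Gibbs
$u$-state $\mu$ supported in $\Lambda$,
\begin{equation}\label{eq.transfer}
\PP(A)\le\vep\ \text{ in all atoms of all leaves of $\Lambda$}\quad\Longrightarrow\quad\mu(A)\le C\vep .
\end{equation}
Let $W_j=\EE(\omega_j\mid\cF_j)$. By bounded distortion and Lemma~\ref{l.cubes},
\begin{equation}\label{eq.submart}
\begin{gathered}
C_0^{-1}\omega_j\le W_j\le C_0\,\omega_j,\qquad W_{j+1}\le MW_j,\\
\EE(W_{j+1}\mid\cF_j)\ge C_0^{-2}\,\frac{m_p}{V}\,W_j\ge2W_j .
\end{gathered}
\end{equation}
In particular $M\ge2$. The next lemma says that the center derivative is unlikely to linger below a
given level.

\begin{lemma}\label{l.occupation}
Let $\sigma\le h$ be a stopping time and $a,b>0$. Conditionally on $\cF_\sigma$, the probability that
there is $t\in(\sigma,h]$ with
$$
\max_{\sigma\le j<t}W_j\le a\quad\text{and}\quad\sum_{\sigma\le j<t}W_j\ge b
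$$
is at most $Ma/b$.
\end{lemma}

\begin{proof}
Let $\tau$ be the first $j\ge\sigma$ such that $W_j>a$ or $j=h$. By \eqref{eq.submart}, the sequence
$W_j-\sum_{i<j}W_i$ is a submartingale, and $W_\tau\le Ma$ whenever $\tau>\sigma$. Optional stopping gives
$$
\EE\Big(\sum_{\sigma\le j<\tau}W_j\ \Big|\ \cF_\sigma\Big)\le\EE(W_\tau-W_\sigma\mid\cF_\sigma)\le Ma .
$$
On the event in the statement we have $t\le\tau$, so Markov's inequality concludes the proof.
\end{proof}

\subsection{Records}

From here on, $\mu$ is as in Proposition~\ref{p.times}. It is invariant under $F$, though possibly not
ergodic. We show that the backward derivative reaches polynomial size.

\begin{lemma}\label{l.records}
For $\mu$-almost every $x$ there are infinitely many $m$ with $\omega_{-m}(x)\ge m^{1/3}$.
\end{lemma}

\begin{proof}
This is clear if $\lambda^c(\mu)<0$, so let $\lambda^c(\mu)=0$. If the lemma is false, there is $L\ge1$
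such that
$$
G=\{x:\omega_{-m}(x)\le Lm^{1/3}\text{ for all }m\ge1\}
$$
has positive measure. Let $\mu_G$ be the normalized restriction of $\mu$ to $G$, and let $T_n$ be the
$n$-th return time to $G$ under $F$. The Birkhoff averages of $\log\omega_1$ tend to zero almost
everywhere, so its integral over the $F$-invariant set $\bigcup_jF^j(G)$ vanishes. Kac's formula and
the invariance of $\mu_G$ under the return map give
\begin{equation}\label{eq.kac}
\int T_n\,d\mu_G\le\frac n{\mu(G)},\qquad\int\log\omega_{T_n}\,d\mu_G=0 .
\end{equation}
Since $F^{T_n}x\in G$, we have
\begin{equation}\label{eq.return}
\omega_j(x)=\omega_{T_n}(x)\,\omega_{j-T_n}(F^{T_n}x)\le L\,T_n^{1/3}\,\omega_{T_n}(x)
\quad\text{for }0\le j\le T_n .
\end{equation}
Let $R_n=\max_{0\le j\le T_n}\omega_j$, and note that $R_n\ge\omega_0=1$. From \eqref{eq.kac},
\eqref{eq.return}, and Jensen's inequality,
$$
\int\log R_n\,d\mu_G\le\tfrac13\log n+C .
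$$
By Markov's inequality, $\mu_G(R_n>n^{1/2})\le3/4$ for large $n$, and $\mu_G(T_n>8n/\mu(G))\le1/8$. So
neither event occurs on a set $G_n$ with $\mu(G_n)\ge\mu(G)/8$. On that set, the case $j=0$ of
\eqref{eq.return}, applied to each of $T_1,\dots,T_n$, gives
$$
\sum_{j=0}^{T_n}\omega_j\ge\sum_{i=1}^n\omega_{T_i}\ge\frac n{LT_n^{1/3}}\ge c\,n^{2/3},
\qquad\text{while}\qquad\max_{j\le T_n}\omega_j\le n^{1/2}.
$$
Now apply Lemma~\ref{l.occupation} with $\sigma=0$, $h>1+8n/\mu(G)$, $a=C_0n^{1/2}$, and
$b=cn^{2/3}/C_0$. By \eqref{eq.transfer} we get $\mu(G_n)\le Cn^{-1/6}$, a contradiction for large $n$.
\end{proof}

\subsection{Descents}

Next we show that an orbit descending from a record is very likely to pass through the start of a
summable segment on its way down. Given $m\ge1$, write $Z_j=\sum_{i=j}^m\omega_i$. Let
$K_0=2^{15}C_0^2M$, and let $A_m$ be the set of points of $\Lambda$ such that
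\begin{itemize}
\item[(a)] $\omega_j\le1$ for $0\le j\le m$;
\item[(b)] $Z_j>K_0\,\omega_j$ for every $j\in[0,m]$ such that $Z_j\ge m^{-1/4}$.
\end{itemize}

\begin{lemma}\label{l.descent}
We have $\mu(A_m)\le Cm^{-7/4}$.
\end{lemma}

\begin{proof}
Take $m$ large, and let $h=m+1$, $\vep=C_0m^{-1/4}$, and $\eta=2C_0^2/K_0$. Then $4M\eta=2^{-12}$. The
sums $Z_j$ depend on the future, so we begin by fixing an approximate value for the total sum.

At a point of $A_m$, let $Z'_j=\sum_{i=j}^mW_i$ and let $z$ be the largest multiple of $\vep$ not
exceeding $Z'_0$. By (a) and \eqref{eq.submart}, $z\in[1/(2C_0),C_0(m+1)]$. So $z$ takes at most
$2m^{5/4}$ values. Define
$$
Y_j=z-\sum_{i<j}W_i ,
$$
so that $Z'_j-\vep<Y_j\le Z'_j$. If $j\le m$ and $Y_j\ge\vep$, then $Z_j\ge m^{-1/4}$ and $Z'_j\le2Y_j$,
and (b) gives $W_j\le C_0^2Z'_j/K_0\le\eta Y_j$. Thus $A_m$ is contained in the union, over the possible
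values of $z$, of the events
$$
E_z=\{Y_h\le0,\ \text{ and }W_j\le\eta Y_j\text{ for all $j<h$ with }Y_j\ge\vep\}.
$$

Fix $z$. The sequence $Y_j$ is now adapted and decreasing. Let $\sigma_l$ be the first $j$ such that
$Y_j\le2^{-l}z$ or $j=h$, and let $l_0=\lfloor\log_2(z/\vep)\rfloor$. On $E_z$, for $0\le l<l_0$, we have
$Y_{\sigma_l}\ge(1-\eta)2^{-l}z$ and $Y_{\sigma_{l+1}}\le2^{-l-1}z$. Therefore
\begin{equation}\label{eq.phase}
W_j\le\eta\,2^{-l}z\ \text{ for }\sigma_l\le j<\sigma_{l+1},
\qquad\sum_{\sigma_l\le j<\sigma_{l+1}}W_j\ge2^{-l-2}z .
\end{equation}
The event \eqref{eq.phase} is $\cF_{\sigma_{l+1}}$-measurable. By Lemma~\ref{l.occupation}, its
conditional probability given $\cF_{\sigma_l}$ is at most $4M\eta$. Consequently,
$$
\PP(E_z)\le2^{-12l_0}\le(2\vep/z)^{12}\le Cm^{-3}.
$$
Sum over $z$ and use \eqref{eq.transfer}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.times}]
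By Lemma~\ref{l.descent}, invariance, and the Borel--Cantelli lemma, $\mu$-almost every $x$ satisfies
$F^{-m}x\notin A_m$ for all large $m$. Moreover, there are arbitrarily large $m$ with
$$
\omega_{-m}(x)=\max_{0\le i\le m}\omega_{-i}(x)\ge m^{1/3}.
$$
To see this, take a large time given by Lemma~\ref{l.records} and replace it by the time at which the
maximum up to that moment is attained.

For such $m$, the point $y=F^{-m}x$ satisfies (a), because $\omega_j(y)=\omega_{j-m}(x)/\omega_{-m}(x)$.
So it violates (b): there is $j\le m$ with $m^{-1/4}\le Z_j(y)\le K_0\,\omega_j(y)$. Multiplying by
$\omega_{-m}(x)$ and writing $n=m-j$, we obtain
$$
m^{1/12}\le\sum_{i=0}^n\omega_{-i}(x)\le K_0\,\omega_{-n}(x).
$$
The first inequality forces $n\to\infty$ as $m\to\infty$. The second one gives \eqref{eq.time} at time
$np$, with $K=pK_0\max_{0\le i<p}\sup w_{-i}$.
\end{proof}

\section{Finiteness and stability of physical measures}\label{s.finite}

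\subsection{Isolation and uniqueness}

\begin{proof}[Proof of Theorem~\ref{t.isolated}]
Let $\mu$ be an ergodic Gibbs $u$-state with $\lambda^c(\mu)\le0$ which is not neutral. If it is
contracting, apply Proposition~\ref{p.future}. Otherwise $\lambda^c(\mu)=0$ and every $\cW^u$-disk in
$\supp\mu$ satisfies \eqref{eq.neutral}. As none of these disks is neutral, none is bounded.
Propositions~\ref{p.times} and~\ref{p.past}, with $\Lambda=\supp\mu$, show that $\mu$ is isolated.
\end{proof}

We call $\mu$ \emph{fluctuating} in the second case of this proof, where $\lambda^c(\mu)=0$ and
$\supp\mu$ contains no bounded disk.

\begin{proof}[Proof of Theorem~\ref{t.minimal}]
Every Gibbs $u$-state has full support. If some ergodic one has $\lambda^c\le0$, it is isolated, and so
it is the only Gibbs $u$-state. By Proposition~\ref{p.gibbs}(2) its basin has full volume. Otherwise
all Gibbs $u$-states have positive center exponent. Then Propositions~\ref{p.gibbs}(2)
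and~\ref{p.positive}(1) put almost every point in the basin of an ergodic SRB measure with positive
center exponent. There is only one such measure, by Corollary~\ref{c.positive}.
\end{proof}

\subsection{Finiteness}

Here we prove Theorem~\ref{t.finite}. Suppose there is an infinite sequence of distinct ergodic SRB
measures $\mu_n$. We may assume that it converges to a Gibbs $u$-state $\nu$. By
Proposition~\ref{p.positive}, for each $a>0$ only finitely many $\mu_n$ have $\lambda^c>a$. So
$\lambda^c(\nu)\le0$, and $\nu$ has an ergodic component $\mu$ which is a Gibbs $u$-state with
$\lambda^c(\mu)\le0$ and $\supp\mu\subset\supp\nu$. By Theorem~\ref{t.isolated}, some open set $U$ isolates
$\mu$. Then $\nu(U)>0$, and so $\mu_n(U)>0$ for all large $n$. This gives $\mu_n=\mu$, a contradiction.
Hence there are finitely many ergodic SRB measures.

Now let $z$ be a typical point for the volume. If $\limsup\frac1n\log\|Df^n\mid E^c_z\|>0$, then $z$ is in
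the basin of an ergodic SRB measure. Otherwise every limit measure of $z$ is a Gibbs $u$-state with
$\lambda^c\le0$. If one of them gives positive weight to a contracting component $\mu$, the orbit of $z$
visits the open set of Proposition~\ref{p.future} infinitely often, and so $z\in B(\mu)$. If not, almost
all ergodic components of each limit measure have $\lambda^c\ge0$, hence $\lambda^c=0$, and they are
fluctuating. We have proved:
\begin{itemize}
\item[($*$)] almost every point is in the basin of an ergodic SRB measure, or has only convex
combinations of fluctuating states as limit measures.
\end{itemize}

\begin{lemma}\label{l.thick}
Let $\mu$ be a fluctuating state whose support contains a $cu$-disk. There is an open set $U$ with
$\mu(U)>0$ such that almost every point whose orbit enters $U$ lies in $B(\mu)$.
\end{lemma}

\begin{proof}
The strong stable leaves through the $cu$-disk cover an open set $U$ that meets $\supp\mu$. If the orbit
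of a point enters $U$, its limit measures are supported in $\supp\mu$. By ($*$), it suffices to show
that every ergodic SRB measure $\nu$ with $\supp\nu\subset\supp\mu$ is equal to $\mu$.

If $\lambda^c(\nu)\le0$, then $\mu$ gives positive weight to any open set that isolates $\nu$, and so
$\nu=\mu$. If $\lambda^c(\nu)>0$, then $\supp\nu$ contains a $cu$-disk. So the points asymptotic to
$\supp\nu$ contain an open set of positive $\mu$-measure, which implies $\supp\mu\subset\supp\nu$. As $\mu$
is isolated, this gives $\nu=\mu$, contrary to $\lambda^c(\mu)=0$.
\end{proof}

Parts (1) and (2) of the theorem follow from ($*$), Lemma~\ref{l.thick}, and
Propositions~\ref{p.positive} and~\ref{p.future}. If at most one measure is thin, part (2) says that
almost every point is in the basin of an ergodic SRB measure, and part (3) follows.

For the other case of (3) we use \cite[Theorem~C]{ACW}: for $f\in\PH_1^k(N)$, an $s$-transverse
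$u$-lamination with the SH property contains a $cu$-disk. The support of a fluctuating state contains a
minimal $u$-lamination, which has the SH property by Corollary~\ref{c.SH}. So Lemma~\ref{l.thick}
applies to every fluctuating state, and we conclude by ($*$). This proves Theorem~\ref{t.finite}.

\subsection{Statistical stability}

Here we prove Theorem~\ref{t.stable}. By Lemma~\ref{l.growth}, the maps in a neighborhood $\cU$ of $f$
have no bounded disks, and the same $p$ works for all of them. The constants $M$, $K$, and $\delta$ are
then uniform on $\cU$ as well. Let $g\in\cU$. By Propositions~\ref{p.times} and~\ref{p.past}, each
ergodic SRB measure of $g$ with $\lambda^c\le0$ is isolated by a ball of radius $\delta$ centered in its
support. The centers are $\delta$-separated, so the number of these measures is uniformly bounded.

Let $\mu$ be an ergodic SRB measure of $g$ with $\lambda^c(\mu)>0$. Iterating a local unstable manifold
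from Proposition~\ref{p.positive}(2), we get a $cu$-disk $\Delta$, almost all of which is in $B(\mu)$, whose
interior contains some $\cW^u_{2r}(y)$. Apply Corollary~\ref{c.SH} with a large uniform $p$. By domination,
we find $x$ in the interior of $\Delta$ such that $Dg^p$ expands every vector of $E^u\oplus E^c$ by a factor
of at least $3$ at all the points $g^{jp}x$. It then expands by at least $2$ on balls of uniform radius
$\delta'$ around them. So the inner radius of $g^{jp}(\Delta)$ around $g^{jp}x$ doubles at each step until it
reaches $\delta'$. Saturating by $\cW^s$, we see that $B(\mu)$ contains a ball of uniform radius, up to zero
volume. This bounds the number of such measures too.

Now assume that $N$ is the only $u$-lamination of $f$. A Hausdorff limit of $u$-laminations of maps
$g_n\to f$ is a $u$-lamination of $f$. So, after reducing $\cU$, every $u$-lamination of every $g\in\cU$ meets
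all the balls found in the last two paragraphs. The proof of Theorem~\ref{t.minimal} then applies to
$g$. In particular $g$ has a unique ergodic SRB measure $\mu_g$.

Finally, let $g_n\to g$ in $\cU$ and let $\nu$ be an accumulation point of $\mu_{g_n}$. It is a Gibbs
$u$-state of $g$. If $\lambda^c(\mu_g)\le0$ there is only one of these, so $\nu=\mu_g$. Otherwise almost all
ergodic components of $\nu$ have positive center exponent. Diffeomorphisms with one-dimensional center
are entropy expansive, locally uniformly \cite{LVY}. So entropy is upper semicontinuous in the pair
formed by the map and the measure. Since each $\mu_{g_n}$ satisfies Pesin's entropy formula, we get
$$
h_\nu(g)\ge\int\log|\det Dg\mid E^u\oplus E^c|\,d\nu .
$$
By Ruelle's inequality, almost every ergodic component of $\nu$ satisfies the entropy formula. Hence it
is an SRB measure (Ledrappier, Young~\cite{LY}, and Brown~\cite{Br} when $k<2$). Again $\nu=\mu_g$, and
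Theorem~\ref{t.stable} is proved.

\section{Robust change of sign}\label{s.example}

We now prove Theorem~\ref{t.example}, by a dissipative variation on the construction of Shub,
Wilkinson~\cite{SW}.

\subsection{The maps}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $e^u$, $e^s$ be its eigenvectors,
normalized to have first coordinate $1$. Let $L$ be the expanding eigenvalue of a large power $A^n$. Take
circle diffeomorphisms $\varphi$ and $\psi=\operatorname{id}+a$ with
$$
\varphi'(t)=1+\vep\cos2\pi t,\qquad\psi'(t)=1+\tfrac12\sin2\pi t,
$$
and write $q=\varphi'/\psi'$. The integral $\int_0^1\log q\,dt$ is strictly decreasing in $\vep\in(0,1)$ and
vanishes at $\vep=1/2$. Let $\beta=\min\{1,k-1\}/2$. By the strict Jensen inequality, there is a small
compact interval $I$ centered at $1/2$ such that
\begin{equation}\label{eq.jensen}
\int_0^1q^\beta\,dt>1\quad\text{for all }\vep\in I .
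\end{equation}
For $\vep\in I$ define a diffeomorphism $f=f_\vep$ of $\TT^2\times S^1$ by
$$
f(x,t)=(\bar x,\bar t\,),\qquad\bar x=A^n\big(x+a(t)e^u\big),\qquad\bar t=\varphi(t)+\bar x_1 .
$$
All estimates below are uniform in $L$ and $\vep$. To a tangent vector $(ue^u+se^s,\tau)$ we associate the
coordinates $v=u+a'(t)\tau$, $c=\tau-u-s$, and $s$. Then $v+c+s=\psi'(t)\tau$, and $Df$ is given by
\begin{equation}\label{eq.derivative}
\bar v=L\psi'(\bar t\,)\,v+a'(\bar t\,)(\bar c+\bar s),\qquad\bar c=q(t)(v+c+s),\qquad\bar s=s/L .
\end{equation}
For large $L$ the cone criterion shows that $f$ is partially hyperbolic, with $E^u\oplus E^c=\{s=0\}$ and
$$
c=O(|v|/L)\text{ on }E^u,\qquad v=O(|c|/L)\text{ on }E^c,\qquad|v|+|c+s|=O(|s|/L)\text{ on }E^s .
$$
The domination gaps are of order $L$ and $\|Df^{\pm1}\|=O(L)$. By the H\"older section theorem
\cite{HPS}, the bundles are $\beta$-H\"older, uniformly near $f$, once $L$ is large. Strong unstable leaves
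are parametrized by $t$. Along them, measuring center vectors by $|c|$,
\begin{equation}\label{eq.rates}
d\bar t/dt=L\psi'(t)\big(1+O(1/L)\big),\qquad\|Df\mid E^c\|=q(t)\big(1+O(1/L)\big).
\end{equation}

\subsection{Moments}

Call a \emph{turn} an arc of $\cW^u$ along which $t$ increases by exactly $1$. Given $b\in\mathbb R$, let
$m^-_j$ and $m_j^+$ be the infimum and the supremum, over all turns, of $\int\|Df^j\mid E^c\|^b\,dt$. The
image of a turn consists of consecutive turns and one piece of a turn. Each of these has a preimage of
length $O(1/L)$, on which both quantities in \eqref{eq.rates} are constant up to a factor $1+O(1/L)$.
Summing over the pieces,
$$
m^-_{j+1}\ge\Big(\int_0^1q^b\,dt-O(1/L)\Big)m^-_j,\qquad
m^+_{j+1}\le\Big(\int_0^1q^b\,dt+O(1/L)\Big)m^+_j .
$$
Take $b=\beta$. By \eqref{eq.jensen}, $m_j^-\to\infty$ when $L$ is large, and so $f_\vep$ has no bounded disk.

At the right endpoint of $I$ there is a small $b>0$ with $\int q^b\,dt<1$, and at the left endpoint there
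is a small $b<0$ with this property. In both cases $m_j^+$ decays exponentially when $L$ is large. By the
Borel--Cantelli lemma, all ergodic Gibbs $u$-states have negative center exponent at the right endpoint,
and positive center exponent at the left one.

\subsection{Minimality}

We check that $\TT^3$ is the only $u$-lamination of $f_\vep$, following \cite{PS}. Fix an interval $J$ around
$t=1/2$ on which $q\le2/3$, and let $J'$ be its middle third. By \eqref{eq.derivative}, there is $C$ such
that the cone field $|v|\le C(|c|+|s|)/L$ is invariant under $Df^{-1}$. When the preimage of the base point
is in $\TT^2\times J$, the map $Df^{-1}$ expands $|c+s|+|s|$ on this cone by a factor of at least $4/3$.

Along strong stable leaves $t$ varies with speed $O(1/L)$, while $\varphi(t\circ f^{-1})=t-x_1$. Consider a
stable arc along which $x_1$ increases by $2$. On its preimage $t$ goes around the whole circle, with speed
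$O(1/L)$. So the preimage contains another such arc inside $\TT^2\times J'$. Repeating this, we find in any
non-empty open set $U$ a point $z$ with $f^{-j}z\in\TT^2\times J'$ for all large $j$. Take a small
two-dimensional disk in $U$, through $z$ and tangent to the cone field. By the expansion above, one of
its backward iterates contains a disk $\Delta$, tangent to the cone field, whose radius is bounded below
independently of $L$.

Every $u$-lamination contains the image of a turn. Along this image, $\bar t-\bar x_1=\varphi(t)$ goes once
around the circle, while $\bar x$ moves with speed of order $L$ along a line of fixed irrational slope. So
this curve becomes arbitrarily dense in $\TT^3$ as $L\to\infty$. Strong unstable leaves are uniformly
transverse to the cone field. Hence, for large $L$, the lamination meets $\Delta$, and by invariance it meets
$U$. So it is all of $\TT^3$.

Thus both parts of Theorem~\ref{t.stable} apply to every $f_\vep$ with $\vep\in I$. Take the union of the
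resulting open neighborhoods, and let $\cU$ be its connected component containing the arc
$(f_\vep)_{\vep\in I}$. The center bundle and $\mu_f$ depend continuously on $f\in\cU$, and therefore so does
$\lambda^c(\mu_f)$. It takes both signs, so it vanishes somewhere on every path in $\cU$ that joins the two
ends of the arc. This proves Theorem~\ref{t.example}.

\medskip

The product of a linear Anosov map with an irrational rotation has neutral disks, and yet it satisfies
the conclusions of Theorem~\ref{t.minimal}. We end by asking whether this is always so.

\begin{question}
Does Theorem~\ref{t.minimal} remain true in the presence of neutral disks, at least for $k\ge2$?
\end{question}

\end{document}
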